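\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage{amssymb}

\def\w{\wedge}
\def\dbar{\bar\partial}
\def\C{{\mathbb C}}
\def\Ok{{\mathcal O}}
\def\I{{\mathcal I}}
\def\m{{\mathfrak m}}
\def\vol{{\rm vol}}
\def\dist{{\rm dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{preex}{Example}
\newenvironment{ex}{\begin{preex}}{\qed\end{preex}}
\numberwithin{equation}{section}

\title[Uniform symbolic topologies]{Division formulas and uniform symbolic topologies on an analytic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a normal, or just locally irreducible, analytic space. We prove that locally on $X$ there is a number $h$ such that $I^{(hm)}\subset I^m$ for all ideals $I$ and all $m$. It follows that every normal domain essentially of finite type over a field of characteristic zero has the uniform symbolic topology property. The proof combines a division formula on $X$, built from the residue current of $X$, with a version of the Ohsawa--Takegoshi theorem for points that holds uniformly across the singular locus.
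\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a reduced analytic space of pure dimension $d\ge1$ and let $I$ be an ideal in one of its local rings $\Ok_{X,x}$. The symbolic power $I^{(m)}$ consists of all $f$ such that $\gamma f\in I^m$ for some $\gamma$ that is a nonzerodivisor modulo $I$. The same definition is used in any Noetherian ring. If $I$ is the ideal of a subvariety, it means that $f$ belongs to $I^m$ at the generic points of the subvariety.

It was discovered in \cite{ELS} and \cite{HH} that $I^{(dm)}\subset I^m$ when $X$ is smooth. A ring in which such an inclusion holds, with a factor independent of $I$ and $m$, is said to have the \emph{uniform symbolic topology property}. Huneke, Katz, and Validashti, \cite{HKV1}, established it for isolated singularities. It has remained an open problem whether it holds for arbitrary normal singularities; see \cite{HKV2}, \cite{DDGHN}, and \cite{Po2}. In this paper we show that it does, for analytic spaces and for algebraic varieties in characteristic zero.

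\begin{thm}\label{main}
Assume that $X$ is locally irreducible, e.g., normal, and let $K\subset X$ be compact. There is an integer $h$ such that
\begin{equation}\label{ustp}
I^{(hm)}\subset I^m
\end{equation}
for every $x\in K$, every ideal $I\subset\Ok_{X,x}$, and every $m\ge1$.
\end{thm}

Local irreducibility is necessary, and $h$ must depend on the singularities; see Section~\ref{exsec}. The theorem has the following algebraic consequences.

\begin{cor}\label{maincor}
(i) If $A$ is a normal domain, essentially of finite type over a field of characteristic zero, then there is an $h$ such that \eqref{ustp} holds for all ideals $I\subset A$ and all $m\ge1$.

\smallskip
\noindent(ii) In Theorem~\ref{main}, \eqref{ustp} holds with the same $h$ for all ideals in the completion of $\Ok_{X,x}$.
\end{cor}

Inclusions with $h$ depending on $I$ go back to Swanson, \cite{Sw}. Apart from regular rings, for which see also \cite{MS}, and isolated singularities, uniform bounds have been found for certain finite extensions of regular rings, \cite{HKV2} and \cite{HK}, for toric rings, \cite{Wa}, and for diagonally $F$-regular rings, \cite{CS}. In positive characteristic Polstra, \cite{Po2}, treats normal domains that have a finite extension which is strongly $F$-regular outside isolated points. For general singularities, \cite{HH} and \cite{Ta} give uniform inclusions after multiplication by a power of the Jacobian ideal, and \cite{Po1} gives the weaker inclusion $P^{(hm)}\subset\m^m$ for primes $P\subset\m$ in a normal affine domain. We know of no earlier proof of \eqref{ustp} without restrictions on the singularities. Our methods say nothing in positive or mixed characteristic, or about complete rings other than those in Corollary~\ref{maincor}.

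\smallskip
In the smooth case \eqref{ustp} comes from the subadditivity of multiplier ideals, which in turn reflects the Ohsawa--Takegoshi theorem, \cite{OT} and \cite{DEL}. That theorem fails for extension from singular points, \cite{GL}. We prove that it survives if the weight at the point is raised to a fixed power. By a plurisubharmonic (psh) function on $X$ we mean one that is locally the restriction of a psh function in the ambient space, and $dV$ is the volume form of a Hermitian metric on $X$.

\begin{thm}\label{extthm}
Assume that $X$ is locally irreducible and let $K\subset X$ be compact. There is a number $\theta\ge1$ with the following property. For each $x\in K$ and each neighborhood $U$ of $x$ there are a neighborhood $V\subset U$ of $x$ and $c>0$ such that, given a psh function $u<0$ in $U$ and a point $z\in V$, one can find $F\in\Ok(V)$ with
\begin{equation}\label{ext}
\sup_V|F|\le1,\qquad \int_V|F|^2e^{-u}\,dV\le1,\qquad |F(z)|^2\ge c\,e^{\theta u(z)}.
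\end{equation}
\end{thm}

The usual $L^2$-methods on $X_{reg}$ give this with $\theta=1$, but with $c$ replaced by a power of the distance from $z$ to $X_{sing}$. That loss is the analytic counterpart of the Jacobian factor in \cite{HH}. We get rid of it by means of the next estimate.

\begin{thm}\label{izumi}
Let $X$ be a locally irreducible subvariety of an open set in $\C^n$, let $K\subset X$ be compact, and let $N>0$. There is a number $C\ge1$ with the following property. For each $x\in K$ and each neighborhood $U$ of $x$ there are a neighborhood $V$ of $x$ and $r_0>0$ such that
\begin{equation}\label{sublevel}
\vol\{y\in X\cap B(z,r);\ u(y)<Cu(z)\}\le r^N
\end{equation}
for all psh functions $u<0$ in $U$, all $z\in V$, and all $r\le r_0$.
\end{thm}

This is a relative of Izumi's theorem, \cite{Iz}, and of its uniform version in \cite{Po1}. The new feature is that $z$ and $r$ vary independently.

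One step in the proof of Theorem~\ref{main} is the known uniform Brian\c con--Skoda theorem, which we rederive using the idea of Andersson and Samuelsson, \cite{AS1}, to represent functions on $X$ by integral formulas in which the singularities enter only through one residue current $R$, and in which the weight is at our disposal. Since $R$ has finite order, a weight adapted to $I$ turns size estimates into membership in $I^m$, with a loss that does not depend on $I$. This is done in Section~\ref{divsec}, and it is used twice in Section~\ref{pfs}. The required size estimate comes from Theorem~\ref{extthm}. In Section~\ref{asympsec} we prove Theorem~\ref{izumi}, and in Section~\ref{extsec} we use it to find a finite projection, depending on $u$ and $z$, such that $u$ is not much smaller than $u(z)$ anywhere on the fiber through $z$. Norms under a fixed finite projection were used for symbolic powers in \cite{HKV2} and \cite{HK}; here it is essential that the projection varies.

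\section{A division formula on $X$}\label{divsec}

In this section $X$ need not be locally irreducible. Assume that $X$ is a subvariety of a ball $\Omega\subset\C^n$. After shrinking $\Omega$ we can choose a Hermitian free resolution of $\Ok_X$. Let
$$
R=R_{n-d}+R_{n-d+1}+\cdots
$$
be the associated residue current, \cite{AW}, where $R_k$ has bidegree $(0,k)$, and let $H$ be a system of Hefer morphisms for the resolution, \cite{A}. The latter are forms of bidegree $(*,0)$, holomorphic in $(\zeta,z)\in\Omega\times\Omega$.

We regard $z$ as a parameter. Let $\delta_\eta$ be interior multiplication with $2\pi i\sum(\zeta_j-z_j)\partial/\partial\zeta_j$ and put $\nabla_\eta=\delta_\eta-\dbar$. A \emph{weight} is a smooth form $g=g_0+\cdots+g_n$, with $g_k$ of bidegree $(k,k)$, such that $\nabla_\eta g=0$ and $g_0=1$ for $\zeta=z$. Products of weights are weights. If $B'\subset\subset B$ are concentric balls in $\Omega$, there is a weight that is holomorphic in $z\in B'$ and is supported in a fixed compact subset of $B$; see \cite[Example~2]{AS1}.

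We need two facts. First, for any weight with these two properties, the Koppelman formula \cite[Proposition~3.1]{AS1} gives
\begin{equation}\label{rep}
\phi(z)=\int_\zeta(HR\w g)_n\,\phi,\qquad z\in X\cap B',\quad \phi\in\Ok(B).
\end{equation}
It is stated there for $z\in X_{reg}$, but both sides are continuous.

Second, by \cite[Proposition~3.3]{AS2} there are a modification $\tau\colon\tilde X\to X$, with $\tilde X$ smooth, and a semi-meromorphic current on $\tilde X$ whose direct image in $\Omega$ is $R\w d\zeta_1\w\ldots\w d\zeta_n$. Shrinking $\Omega$ again, we may assume that this current has finite order $M$. Thus, if $\beta$ is a smooth form with support in a compact set $S\subset\Omega$ and $\psi$ is a smooth function, then
\begin{equation}\label{order}
\Big|\int_\zeta(HR\w\psi\beta)_n\Big|\le C\|\beta\|_{C^M}\|\psi\circ\tau\|_{C^M(\tau^{-1}S)},
\end{equation}
locally uniformly in $z$.

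The following uniform Brian\c con--Skoda theorem is due to Huneke, \cite{Hu}, and in the analytic setting to Andersson, Samuelsson, and Sznajdman, \cite{ASS}. We need it with one constant for all points of a compact set, so we derive it from \eqref{rep}, using a weight of the kind introduced in \cite{Be}.

\begin{prop}\label{bs}
For each compact $K\subset X$ there is an integer $\mu\ge0$ such that the following holds. If $x\in K$, $a=(a_1,\ldots,a_k)$ generates the ideal $I\subset\Ok_{X,x}$, $m\ge1$, and $\phi\in\Ok_{X,x}$ satisfies $|\phi|\le C|a|^{m+\mu}$ on $X$ near $x$, then $\phi\in I^m$.
\end{prop}

\begin{proof}
By compactness we may assume that $X\subset\Omega$ as above. We claim that $\mu=M+2d+1$ will do. Choose balls $B'\subset\subset B$ centered at $x$ such that $\phi$ and $a$ extend holomorphically to a neighborhood of $\overline B$ and the estimate holds on $X\cap B$. Let $g$ be a weight as in \eqref{rep}, with support in $S\subset B$, and choose holomorphic $(1,0)$-forms $H^a_j$ with $\delta_\eta H^a_j=a_j(\zeta)-a_j(z)$. Put $t=(|a(\zeta)|^2+\epsilon^2)^{1/2}$ and $\sigma=\overline{a(\zeta)}/t^2$. Then
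$$
g_\epsilon=1-\nabla_\eta(\sigma\cdot H^a)=\sigma\cdot a(z)+\dbar\sigma\cdot H^a+\epsilon^2/t^2
$$
is a weight that is holomorphic in $z$. We apply \eqref{rep} with the weight $g_\epsilon^{m+d}\w g$, and expand $g_\epsilon^{m+d}$ in terms
$$
(\sigma\cdot a(z))^i\,(\dbar\sigma\cdot H^a)^l\,(\epsilon^2/t^2)^j,\qquad i+l+j=m+d.
$$
Since $R$ has degree at least $n-d$ in $d\bar\zeta$, only terms with $l\le d$ contribute. The terms with $i\ge m$ give a function $\phi_\epsilon$ in the ideal $(a)^m$ of $\Ok(B')$.

In the remaining terms $i\le m-1$, and hence $j\ge1$. They give a finite sum of integrals as in \eqref{order}, where $\beta$ is independent of $\epsilon$ and $\psi$ is the product of $\phi$, $(\epsilon^2/t^2)^j$, $i$ components of $\sigma$, and $l$ first order derivatives of such components.

We estimate $\psi\circ\tau$ in finitely many charts on $\tilde X$ that cover $\tau^{-1}S$, and omit $\tau$ from the notation. Let $D^\alpha$ be a derivative of order $|\alpha|\le M$. Since $a$ is Lipschitz, $|a|\le2|a(p)|$ in a ball of radius $c|a(p)|$ around any point $p$. Cauchy's estimates therefore give $|D^\alpha\phi|\lesssim t^{m+\mu-|\alpha|}$. By direct differentiation,
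$$
|D^\alpha\sigma|\lesssim t^{-1-|\alpha|},\quad
|D^\alpha(\partial\sigma/\partial\bar\zeta)|\lesssim t^{-2-|\alpha|},\quad
|D^\alpha(\epsilon^2/t^2)^j|\lesssim\epsilon^2t^{-2-|\alpha|}.
$$
Hence
$$
|D^\alpha\psi|\lesssim\epsilon^2t^{m+\mu-i-2l-2-M}\lesssim\epsilon^2,
$$
because the exponent of $t$ is nonnegative. It follows that $\phi_\epsilon\to\phi$ locally uniformly on $X\cap B'$ when $\epsilon\to0$. The sections of a coherent ideal sheaf on a reduced space form a closed subspace, \cite[Ch.~V, \S6]{GR}, so $\phi\in I^m$.
\end{proof}

\begin{cor}\label{bsl2}
With the same notation, assume that the zero set of $a$ is nowhere dense in $X$. If $F\in\Ok_{X,x}$ and $|F|^2|a|^{-2(\mu+d+1)}$ is integrable on $X$ near $x$, then $F\in I$.
\end{cor}

\begin{proof}
Let $z\in X$ be close to $x$ with $a(z)\ne0$, and put $\rho=c|a(z)|$, where $c$ is so small that $|a|\le2|a(z)|$ in $B(z,\rho)$. By the submean value inequality on $X$, which follows from the Lelong--Jensen formula, \cite[Ch.~III]{De},
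$$
|F(z)|^2\lesssim\rho^{-2d}\int_{X\cap B(z,\rho)}|F|^2\,dV\lesssim|a(z)|^{2(\mu+1)}.
$$
By continuity this holds for all $z$ near $x$, and Proposition~\ref{bs} applies with $m=1$.
\end{proof}

\section{The sublevel set estimate}\label{asympsec}

In this section we prove Theorem~\ref{izumi}. We begin with the smooth case, which is a well-known Remez type inequality. Lebesgue measure in $\C^d$ is denoted by $\lambda$.

\begin{lma}\label{remez}
For each $N$ there is a constant $C(N)\ge1$, depending only on $N$ and $d$, such that the following holds. Let $w<0$ be psh in $B(p,T)\subset\C^d$, $w\not\equiv-\infty$, where $T\le1/6$, and let $0<\rho\le T^2$. Then
$$
\lambda\big\{p'\in B(p,\rho);\ w(p')<C(N)\sup\nolimits_{B(p,\rho)}w\big\}<\rho^N.
$$
\end{lma}

\begin{proof}
The function $M(t)=\sup_{B(p,t)}w$ is convex in $\log t$ and negative for $t<T$. With $M=M(\rho)$ we thus have
$$
M(5\rho)-M\le\frac{|M|\log5}{\log(T/\rho)}<\nu:=\frac{4|M|}{\log(1/\rho)}.
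$$
Take $p_1$ in the closure of $B(p,\rho)$ with $w(p_1)=M$. Then $\psi=(w-M)/\nu$ vanishes at $p_1$ and is less than $1$ in $B(p_1,4\rho)$. By \cite[Theorem~4.4.5]{Ho} the integral of $e^{-\psi}$ over $B(p_1,2\rho)\supset B(p,\rho)$ is at most $C_d\rho^{2d}$. Where $w<CM$ we have $e^{-\psi}>\rho^{-(C-1)/4}$, so this set has measure at most $C_d\rho^{2d+(C-1)/4}$. Since $\rho\le1/36$, this is less than $\rho^N$ if $C$ is large.
\end{proof}

Now let $x_0\in X\subset\C^n$, and let $\pi$ be an orthogonal projection onto $\C^d$ that is finite on $X$ at $x_0$. There are a neighborhood $Y$ of $x_0$ in $X$ and a ball $D$ around $\pi x_0$ such that $\pi\colon Y\to D$ is a branched covering, say with $q$ sheets. It is unbranched over the complement of some hypersurface $\Delta$, and we put
$$
\delta(y)=\dist(\pi y,\Delta),\qquad Y^\circ=\{y\in Y;\ \delta(y)>0\}.
$$
After shrinking $D$, all these sets and functions are globally subanalytic. Let $L\subset Y$ be the intersection of $X$ with a small closed ball around $x_0$.

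We use three standard facts, see, e.g., \cite{Ch}. In the first two, $p$ stays in a compact subset of $D$ and $t$ is small.

\smallskip
\noindent(a) Each component of $\pi^{-1}B(p,t)$ is a branched covering of $B(p,t)$ with at most $q$ sheets, and has diameter $\lesssim t^{1/q}$. Indeed, each coordinate satisfies a monic equation of degree $q$ over $\Ok(D)$, so over $B(p,t)$ its values lie in $q$ discs of radius $\lesssim t^{1/q}$.

\smallskip
\noindent(b) If $0<\epsilon\le t$, then the points of $B(p,t)$ within distance $\epsilon$ of $\Delta$ form a set of measure $\lesssim\epsilon^2t^{2d-2}$. This follows from the upper and lower bounds for the area of $\Delta$ in balls.

\smallskip
\noindent(c) Let $u$ be psh on a branched covering of a ball, and let $w_j(p)$ be the sum of the $j$ largest values of $u$ on the fiber over $p$, counted with multiplicities. Then $w_j$ is psh or identically $-\infty$. In fact, if $u$ is continuous, then $w_j$ is continuous, and it is psh outside the branch locus as a maximum of sums of psh functions. In general $u$ is, near a given fiber, a decreasing limit of continuous psh functions.

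\smallskip
The next lemma is a quantitative form of local irreducibility.

\begin{lma}\label{path}
For each integer $k\ge1$ there are $\kappa,b>0$ such that, for all small $t$, any two points $y,y'\in L$ with $|y-y'|\le t$ and $\delta(y),\delta(y')\ge t^k$ can be joined by a path in $Y\cap B(y,t^\kappa)$ on which $\delta>t^b$.
\end{lma}

\begin{proof}
We use two properties of globally subanalytic sets, see \cite{DM}. By cell decomposition, the condition that two points belong to the same component of a member of a subanalytic family is subanalytic. Moreover, a subanalytic function of $t>0$ is either zero or asymptotic to a multiple of a rational power of $t$ when $t\to0$.

Let $\epsilon(t)$ be the infimum of all $\epsilon$ such that any $y,y'\in L\cap Y^\circ$ with $|y-y'|\le t$ can be joined in $Y^\circ\cap B(y,\epsilon)$. Given $\epsilon$, cover $L$ by finitely many connected open sets $O_i\subset Y$ of diameter less than $\epsilon$. Since $X$ is locally irreducible, $O_i$ is irreducible, and so $O_i\cap Y^\circ$ is connected. Hence $\epsilon(t)\le\epsilon$ as soon as $t$ is less than a Lebesgue number of the cover. Thus $\epsilon(t)\to0$. Since $\epsilon(t)$ is subanalytic, there is a rational $\kappa\in(0,1)$ such that $\epsilon(t)<t^\kappa$ for small $t$.

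For such $t$, let $\epsilon'(t)$ be the supremum of all $\epsilon'\le1$ such that every pair $y,y'$ as in the lemma can be joined in $Y\cap B(y,t^\kappa)\cap\{\delta>\epsilon'\}$. Each pair is joined by a path in the open ball on which $\delta$ has a positive minimum. The same path, prolonged by short arcs, serves for all nearby pairs. The pairs form a compact set, so $\epsilon'(t)>0$. Since $\epsilon'(t)$ is subanalytic, it exceeds $t^b$ for some $b$ and all small $t$.
\end{proof}

\begin{prop}\label{key}
For each integer $N\ge2d$ there is a constant $C'$ with the following property. For each interior point $x$ of $L$ and each neighborhood $U$ of $x$ there are a neighborhood $V$ of $x$ and $r_0>0$ such that
$$
\sup_Eu\ge C'u(z)
$$
whenever $u<0$ is psh in $U$, $z\in V$, $r\le r_0$, and $E\subset X\cap B(z,r)$ is a Borel set with $\lambda(\pi E)\ge r^N$.
\end{prop}

\begin{proof}
Choose $T\le1/6$ so small that the component $W$ of $\pi^{-1}B(\pi x,2T)$ that contains $x$ lies in $U$. Let $V$ be a small neighborhood of $x$, so that $B(p_0,T)\subset B(\pi x,2T)$, where $p_0=\pi z$. Below, $r$ is small in a way that may depend on $x$ and $T$, but not on $u$, $z$, or $E$. We may assume that $u(z)>-\infty$.

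By Lemma~\ref{path} with $t=r^{1/2q}$ and $k=2qN$, there are $\kappa\in(0,1)$ and $b>N$, depending only on $N$ and the covering $Y\to D$, such that for small $r$:

\smallskip
\noindent$(*)$ Any two points of $Y\cap B(z,r^{1/2q}/2)$ at which $\delta\ge r^N$ can be joined by a path in $Y\cap B(z,r^\kappa)\cap\{\delta>r^b\}$.

\smallskip
Put $\rho=r^{2b}$ and
$$
W_r=\{y\in W;\ |\pi y-p_0|<r^\kappa,\ \delta(y)>r^b\}.
$$
For $y\in W_r$, let $\sigma_y$ be the inverse branch of $\pi$ on $B(\pi y,r^b)$ that takes $\pi y$ to $y$, and define
$$
s(y)=-\sup_{B(\pi y,\rho)}u\circ\sigma_y>0.
$$
We will compare $s$ with $u(z)$ at one point and with $\sup_Eu$ at another, and then show that $s$ varies by a bounded factor along a path between them.

\smallskip
\emph{Step 1.} Let $w$ be the maximum of $u$ on the fibers of the component of $\pi^{-1}B(p_0,r)$ that contains $z$. By (c), $w$ is negative and psh in $B(p_0,r)$, and $w(p_0)\ge u(z)$. By (b), the set $G$ of points in $B(p_0,r)$ at distance at least $r^N$ from $\Delta$ fills at least half of this ball. The submean value inequality therefore gives $u(z)\le\frac12\sup_Gw$. Hence the component contains a point $y'$ with $\delta(y')\ge r^N$ and $u(y')\ge3u(z)$. By (a), $|y'-z|\lesssim r^{1/q}$, and
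\begin{equation}\label{ett}
s(y')\le3|u(z)|.
\end{equation}

Since $W\cap Y^\circ$ is connected and contains $y'$, $u$ is not identically $-\infty$ on any open subset of it. Thus $s$ is finite. It is also continuous, because the supremum of a psh function over a ball is continuous in the radius, and hence in the center.

\smallskip
\emph{Step 2.} Let $E'=E\cap\{\delta\ge r^N\}$. By (b), $\lambda(\pi E')\ge r^N/2$. We can cover $\pi E'$ by at most $\rho^{-2d}$ balls $B(p,\rho)$ with $p\in\pi E'$. For one of these balls and one of the sheets $\sigma$ over it,
$$
\lambda\big(B(p,\rho)\cap\sigma^{-1}E'\big)\ge\rho^{2d}r^N/2q\ge\rho^{2d+1}.
$$
Let $y=\sigma(p)$. Then $\delta(y)\ge r^N$, and $|y-z|\lesssim r^{1/q}$ by (a). Lemma~\ref{remez}, applied to $u\circ\sigma$ in $B(p,r^b)$, gives
\begin{equation}\label{tva}
\sup_Eu\ge-C_1s(y),\qquad C_1=C(2d+1).
\end{equation}

\smallskip
\emph{Step 3.} Let $q'\le q$ be the number of sheets of $W$, and let $w_1,\ldots,w_{q'}$ be the functions in (c) for this covering. They are negative and psh in $B(p_0,T)$. Put
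$$
A_j=-\sup_{B(p_0,2r^\kappa)}w_j.
$$
Fix $p\in\pi W_r$, and let $s_1\le\cdots\le s_{q'}$ be the values of $s$ on the fiber over $p$, with corresponding branches $\sigma_1,\ldots,\sigma_{q'}$. The ball $B(p,\rho)$ is contained in $B(p_0,2r^\kappa)$, and its measure is at least $(2r^\kappa)^{N'}$ if $N'=1+4db/\kappa$. Thus, by Lemma~\ref{remez},
\begin{equation}\label{tre}
A_j\le-\sup_{B(p,\rho)}w_j\le C_2A_j,\qquad C_2=C(N').
\end{equation}
We claim that also
\begin{equation}\label{fyra}
s_j\le-\sup_{B(p,\rho)}w_j\le qC_1s_j.
\end{equation}
At each point of $B(p,\rho)$ at most $j-1$ of the values $u\circ\sigma_i$ exceed $-s_j$, and all of them are negative. This gives the first inequality. By Lemma~\ref{remez}, outside a set of measure less than $q\rho^{2d+1}<\lambda(B(p,\rho))$ we have $u\circ\sigma_i\ge-C_1s_i$ for all $i$. At such a point $w_j\ge-C_1(s_1+\cdots+s_j)$, which gives the second inequality.

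By \eqref{tre} and \eqref{fyra}, all values of $\log s$ on $W_r$ lie in the union of the $q'$ intervals
$$
\big[\log(A_j/qC_1),\ \log(C_2A_j)\big],
$$
each of which has length $\log(qC_1C_2)$. By $(*)$, the points $y$ and $y'$ are joined by a path in $W_r$. The continuous function $\log s$ maps this path onto an interval contained in the union, so
$$
s(y)\le(qC_1C_2)^qs(y').
$$
In view of \eqref{ett} and \eqref{tva}, the proposition holds with $C'=3C_1(qC_1C_2)^q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{izumi}]
By compactness it is enough to consider $x$ close to a given point $x_0$, and we may assume that $N\ge2d$ is an integer. After a generic unitary change of coordinates, all the coordinate projections $\pi_J\colon\C^n\to\C^d$, $|J|=d$, are finite on $X$ at $x_0$. Let $C$ be larger than the constants $C'$ that Proposition~\ref{key} gives for these projections and the exponent $N+1$.

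Let $E$ be the set in \eqref{sublevel}; it is empty if $u(z)=-\infty$. Since $dV=\sum_J\pi_J^*d\lambda$ on $X_{reg}$, we have $\vol(E)\lesssim\sum_J\lambda(\pi_JE)$. If $\vol(E)>r^N$ and $r$ is small, then $\lambda(\pi_JE)\ge r^{N+1}$ for some $J$. Hence $C'u(z)\le\sup_Eu\le Cu(z)$, which is impossible since $u(z)<0$.
\end{proof}

\section{Extension from points}\label{extsec}

We now prove Theorem~\ref{extthm}. By compactness we may assume that $X$ is embedded in an open set in $\C^n$, $n>d$, and that $dV$ is the induced volume form. Let $C$ be the constant in Theorem~\ref{izumi} for $N=2d+1$, and let $q_0$ be the largest multiplicity of $X$ at a point of $K$. We will see that one can take
$$
\theta=\binom nd q_0C.
$$

Fix $x\in K$ and $U$. Choose orthonormal coordinates centered at $x$ such that each coordinate subspace of dimension $n-d$ meets the tangent cone of $X$ at $x$ only at $0$. For each $J$ with $|J|=d$, write $\zeta=(\zeta',\zeta'')$, where $\zeta'=\zeta_J$, and consider the projections
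$$
\pi_A\zeta=\zeta'+A\zeta'',\qquad A\in\C^{d\times(n-d)},\quad\|A\|<\alpha.
$$
If $\alpha$ and $\epsilon$ are small, then $X\cap\overline{B(0,\epsilon)}\subset U$, and on this set
\begin{equation}\label{cone}
|\pi_A\zeta|\ge c_0|\zeta|
\end{equation}
for some $c_0>0$ and all $J$ and $A$. Let $D=B(0,c_0\epsilon/2)\subset\C^d$ and $X_A=X\cap B(0,\epsilon)\cap\pi_A^{-1}D$. Then $\pi_A\colon X_A\to D$ is a branched covering. Its number of sheets $q$ is the multiplicity of $X$ at $x$, see \cite[\S11]{Ch}, so $q\le q_0$.

\begin{prop}\label{fiber}
There is a neighborhood $V$ of $x$ such that, for each $J$, each psh function $u<0$ in $U$, and each $z\in V$, one can find $A$ with $\|A\|<\alpha$ such that $u(y)\ge Cu(z)$ for all $y\in X_A$ with $\pi_Ay=\pi_Az$.
\end{prop}

\begin{proof}
Let $E=\{u<Cu(z)\}$; notice that $z\notin E$. For $r\le r_0$, let $E_r$ be the part of $E$ where $r/2\le|y-z|<r$. By Theorem~\ref{izumi}, $\vol(E_r)\le r^{2d+1}$ if $z$ is close to $x$. Say that $A$ \emph{hits} a set if $\pi_A(y-z)=0$ for some $y$ in the set.

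Suppose that $S\subset E_r$ has diameter at most $t$, where $t$ is much smaller than $r$. Take $y\in S$ and put $v=y-z$. If $A$ hits $S$, then $|v'+Av''|\lesssim t$. Since $|v|\ge r/2$, this forces $|v''|\gtrsim r$. Each of the $d$ rows of $A$ is then confined to a set of measure $\lesssim(t/r)^2$. Thus the matrices that hit $S$ form a set of measure $\lesssim(t/r)^{2d}$.

The volume on $X$ is the $2d$-dimensional Hausdorff measure. Covering $E_r$ by small sets, we conclude that the matrices that hit $E_r$ form a set of outer measure at most
$$
C_3r^{-2d}\vol(E_r)\le C_3r,
$$
where $C_3$ is independent of $u$, $z$, and $r$. Choose $r_1\le r_0$ such that $2C_3r_1$ is less than the measure of $\{\|A\|<\alpha\}$. Summing over $r=2^{-k}r_1$, $k\ge0$, we find an $A$ that does not hit $E\cap B(z,r_1)$. Finally, by \eqref{cone}, if $V$ is small enough, then for all $z\in V$ and all $A$ the fiber of $X_A$ through $z$ is contained in $B(z,r_1)$.
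\end{proof}

\begin{proof}[Proof of Theorem~\ref{extthm}]
We may assume that $\alpha$ is so small that, for any choice of one matrix $A_J$ for each $J$,
\begin{equation}\label{volume}
dV\le2\sum_J\pi_{A_J}^*d\lambda\quad\text{on }X_{reg}.
\end{equation}
This is possible because the holomorphic $d$-forms defined by the $\pi_{A_J}$ are close to the orthonormal basis $d\zeta_J$. Let $V$ be as in Proposition~\ref{fiber}, and so small that it is contained in $X_A\cap\pi_A^{-1}(D/2)$ for all $J$ and $A$.

If $u(z)=-\infty$ we take $F=0$. Otherwise, for each $J$, let $A=A_J$ be given by Proposition~\ref{fiber}, and let $w$ be the sum of $u$ over the fibers of $X_A\to D$. By (c) in Section~\ref{asympsec}, $w$ is psh in $D$. Moreover,
$$
w<0,\qquad w\circ\pi_A\le u,\qquad w(\pi_Az)\ge qCu(z).
$$
The Ohsawa--Takegoshi theorem for a point in the ball $D$, \cite{OT}, provides $G\in\Ok(D)$ such that
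$$
\int_D|G|^2e^{-w}\,d\lambda\le1,\qquad|G(\pi_Az)|^2\ge c_1e^{w(\pi_Az)},
$$
where $c_1>0$ depends only on $D$. Since $w<0$, $G$ is bounded in $D/2$ by a constant that depends only on $D$. Thus $F_J=G\circ\pi_A$ is uniformly bounded in $V$, and
$$
\int_V|F_J|^2e^{-u}\,\pi_A^*d\lambda\le q,\qquad|F_J(z)|^2\ge c_1e^{q_0Cu(z)}.
$$
In view of \eqref{volume}, a fixed small multiple of $\prod_JF_J$ satisfies \eqref{ext}.
\end{proof}

\section{Proofs of Theorem~\ref{main} and Corollary~\ref{maincor}}\label{pfs}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $K'$ be a compact neighborhood of $K$. Let $\mu$ and $\theta$ be the constants in Proposition~\ref{bs} and Theorem~\ref{extthm} for $K'$, and put $s=\mu+d+1$. We will prove that
\begin{equation}\label{size}
f\in I^{(\ell)}\quad\Longrightarrow\quad|f|\lesssim|a|^{\ell/\theta s}\ \text{ near }x,
\end{equation}
where $a$ is a tuple of generators of $I$. If $h\ge\theta s(1+\mu)$ and $\ell=hm$, then $\ell/\theta s\ge m+\mu$, and so $f\in I^m$ by Proposition~\ref{bs}.

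Since $\Ok_{X,x}$ is a domain, we may assume that $I\ne0$ and $f\ne0$. Let $\gamma f\in I^\ell$, where $\gamma$ is a nonzerodivisor modulo $I$. Choose a neighborhood $U\subset K'$ of $x$ in which $a$, $f$, and $\gamma$ are defined and the zero set of $a$ is nowhere dense, and let $\I$ be the ideal sheaf generated by $a$. By coherence we can take $U$ so small that $\gamma f$ is a section of $\I^\ell$ and multiplication by $\gamma$ is injective on $\Ok_X/\I$. We may also assume that $|f|<1$ in $U$. Apply Theorem~\ref{extthm} to
$$
u=\frac s\ell\log|f|^2.
$$
We get a neighborhood $V$ of $x$, which we may take to be Stein, and for each $z\in V$ a function $F_z\in\Ok(V)$ that satisfies \eqref{ext}.

We claim that $F_z$ is a section of $\I$. Near a point of $V$ where $\gamma\ne0$ we have $|f|\lesssim|a|^\ell$, and hence $e^{-u}\gtrsim|a|^{-2s}$. By Corollary~\ref{bsl2}, $F_z$ belongs to $\I$ at such a point. Thus the class of $F_z$ in $\Ok_X/\I$ has support in $\{\gamma=0\}$. By the Nullstellensatz it is locally annihilated by a power of $\gamma$, and so it vanishes.

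By Cartan's Theorem~B, $(b_j)\mapsto\sum b_ja_j$ maps $\Ok(V)^k$ onto the Fr\'echet space $\I(V)$. Let $V'\subset\subset V$ be a neighborhood of $x$. Since $|F_z|\le1$, the open mapping theorem gives a constant $C_4$, independent of $z$, such that $|F_z|\le C_4|a|$ in $V'$. Evaluating at $z$ we obtain
$$
c\,|f(z)|^{2\theta s/\ell}=c\,e^{\theta u(z)}\le|F_z(z)|^2\le C_4^2|a(z)|^2,\qquad z\in V',
$$
which is \eqref{size}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
Throughout, $\gamma f\in I^{hm}$, where $\gamma$ is a nonzerodivisor modulo $I$, and we are to show that $f\in I^m$.

\smallskip
(i) We may assume that $A$ is not a field. Suppose first that $A$ is of finite type over $\C$. Then ${\rm Spec}\,A$ is open in a normal projective variety $X$, which is a compact normal analytic space. Let $h$ be given by Theorem~\ref{main} with $K=X$. For each maximal ideal $x$ of $A$, the map $A_x\to\Ok_{X,x}$ is faithfully flat. Hence $\gamma$ is a nonzerodivisor modulo $I\Ok_{X,x}$, so $f\in I^m\Ok_{X,x}$, and therefore $f\in I^mA_x$. Thus $f\in I^m$. The same conclusion holds for a finite product of such rings.

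Next let $A$ be of finite type over a field $k$ of characteristic zero. Write $A=A_0\otimes_{k_0}k$, where $k_0\subset k$ is a finitely generated field, and fix an embedding $k_0\subset\C$. Then $A_\C=A_0\otimes_{k_0}\C$ is a finite product of normal domains; let $h$ be its constant. Generators of $I$, the elements $f$ and $\gamma$, and the relation between them are defined over a finitely generated extension $k_1\subset k$ of $k_0$. Let $I_1$ be the resulting ideal in $A_1=A_0\otimes_{k_0}k_1$. Since $A_1/I_1\subset A/I$, $\gamma$ is a nonzerodivisor modulo $I_1$. Extend the embedding of $k_0$ to $k_1$. Then $A_1\to A_\C$ is faithfully flat, and as before $f\in I_1^m\subset I^m$.

Finally, a normal domain essentially of finite type is a localization of a normal domain of finite type. The property passes to localizations, as one sees by contracting $I$ and clearing denominators.

\smallskip
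(ii) Now $I=(a_1,\ldots,a_k)$, $f$, and $\gamma$ are formal. Let $S$ be a matrix whose columns generate the relations among $a_1,\ldots,a_k,\gamma$. Since $\gamma$ is a nonzerodivisor modulo $I$, the last row $S_{k+1}$ of $S$ has entries in $I$. Thus we have a formal solution to the polynomial system
$$
(a,\gamma)S=0,\qquad S_{k+1}=aT,\qquad\gamma f=\sum_{|\alpha|=hm}c_\alpha a^\alpha
$$
in the unknowns $a,\gamma,f,S,T,c$. By Artin's theorem, \cite{Ar}, for each $N$ there is a solution $a',\gamma',f',S',T',c'$ in $\Ok_{X,x}$ that agrees with the formal one modulo $\m^N$.

A complex of finite modules over a Noetherian local ring that is sufficiently close, $\m$-adically, to an exact one is exact; see \cite[Lemma~3.1]{CJ}. Hence, for large $N$, the columns of $S'$ generate the relations among $a',\gamma'$, first over the completion and then over $\Ok_{X,x}$ by faithful flatness. Since $S'_{k+1}=a'T'$, it follows that $\gamma'$ is a nonzerodivisor modulo $(a')$. By Theorem~\ref{main}, $f'\in(a')^m$, and so $f\in I^m+\m^N$. As $N$ is arbitrary, $f\in I^m$ by Krull's theorem.
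\end{proof}

\section{Examples}\label{exsec}

We conclude with two simple examples. They show that the hypothesis on $X$ cannot be dropped, and that the constants cannot be bounded in terms of the dimension.

\begin{ex}
Assume that $X$ is reducible at $x$ and let $P$ be a minimal prime of $\Ok_{X,x}$. There is a $\gamma\notin P$ such that $\gamma P=0$, so $P^{(\ell)}=P\ne0$ for all $\ell$. Since $P\ne P^2$, \eqref{ustp} fails for every $h$. Thus the conclusion of Theorem~\ref{main} holds for all compact $K$ if and only if $X$ is locally irreducible.
\end{ex}

\begin{ex}
Let $X=\{\zeta_1\zeta_2=\zeta_3^k\}\subset\C^3$, $k\ge2$, and let $P=(\zeta_1,\zeta_3)$ be the ideal of the line $Z=\{\zeta_1=\zeta_3=0\}$. At the origin $\zeta_1\in P^{(k)}$ but $\zeta_1\notin P^2$. Hence $h>k/2$ in Theorem~\ref{main}.

Now let $u=k^{-1}\log|\zeta_1|^2$. Near a generic point of $Z$ we have $e^{-u}\sim|\zeta_3|^{-2}$, so any $F$ as in \eqref{ext} vanishes on $Z$. Since $|F|\le1$, it follows that $|F|\lesssim|\zeta_1|+|\zeta_3|$ near $0$, uniformly in $F$. Taking $z=(t,t^{k-1},t)$ we get $|t|^{2\theta/k}\lesssim|t|^2$ when $t\to0$. Hence $\theta\ge k$ in Theorem~\ref{extthm}.
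\end{ex}

\def\listing#1#2#3{{\sc #1}:\ {\it #2},\ #3.}

\end{document}
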